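\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\CC{{\mathbb{C}}}
\def\NN{{\mathbb{N}}}
\def\Sep{{\mathfrak{S}}}
\def\OCA{\mathrm{OCA}}
\def\MA{\mathrm{MA}_{\aleph_1}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[Semiprime Banach algebras]{Derivations and complete norms on semiprime Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an old problem whether the theorems of Johnson and Sinclair on semisimple Banach algebras remain true for semiprime ones. We show that the Open Colouring Axiom together with Martin's Axiom gives an affirmative answer: every semiprime Banach algebra has a unique complete algebra norm, and all its derivations are continuous. Neither commutativity nor separability is assumed. Under the same axioms, the separating ideal of every derivation on a Banach algebra, and of every isomorphism between Banach algebras, is nilpotent. In particular, if ZFC is consistent, it cannot refute any of these statements.
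\end{abstract}

\maketitle

\section{Introduction}

B.E. Johnson proved in 1967 that any two complete algebra norms on a semisimple Banach algebra are equivalent \cite{John}. A year later he and A.M. Sinclair showed that derivations on such an algebra are continuous \cite{JS68}. Both conclusions can fail in the presence of a nilpotent ideal, as one sees by giving a Banach space the zero product. It is natural to ask whether nilpotent ideals are the only obstruction. An algebra without non-zero nilpotent ideals is called \emph{semiprime}, and the questions are these:
\begin{enumerate}[$(Q1)$]
\item Does every semiprime Banach algebra have a unique complete algebra norm, up to equivalence?
\item Is every derivation on a semiprime Banach algebra continuous?
\end{enumerate}

A systematic study of these problems goes back to J. Cusack \cite{Cus}, who showed that a counterexample would produce a topologically simple radical Banach algebra. Question $(Q2)$ is known to be equivalent to asking whether the separating ideal of every derivation on a Banach algebra is nilpotent. Much of the later work concerns commutative algebras. W.G. Bade and P.C. Curtis related discontinuity to the existence of certain closed prime ideals \cite{BC}. R.V. Garimella answered $(Q2)$ for unital commutative algebras with only countably many non-closed prime ideals \cite{Gar87,Gar93}, and V. Runde obtained further reductions and special cases \cite{Run}. Accounts of the subject can be found in \cite{Dales} and \cite{Vil}. As far as we know, the literature contains no answer to either question for general semiprime algebras, in any model of set theory.\smallskip

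We prove that both answers are affirmative under Todor\v{c}evi\'c's Open Colouring Axiom $\OCA$ and Martin's Axiom $\MA$. These axioms are jointly consistent relative to ZFC. Our result is therefore of the same kind as the theorem of Solovay and Woodin that, consistently, every homomorphism from $C(K)$ into a Banach algebra is continuous (see \cite{DW}). We do not decide whether the additional axioms can be removed, and we do not treat epimorphisms with non-closed kernel.\smallskip

Section 3 uses no additional axioms. There we study \emph{intertwining mappings}, a class which contains derivations and the identity mapping between two complete norms. Starting from a quasinilpotent, non-nilpotent element of the separating ideal, we construct a pencil $q-\lambda p$ with two properties (Proposition \ref{p pencil}). It behaves algebraically like $p(t-\lambda)$, where $t$ is an unbounded operator, and it satisfies a resolvent estimate on every rational circle. The construction needs only separate left and right approximations, with no bound on the approximating elements. This is what makes it available in non-commutative algebras.\smallskip

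In section 4 we show that, under $\OCA$ and $\MA$, such an element cannot exist (Theorem \ref{t main}). The resolvent estimate and $\OCA$ give an uncountable family of congruences modulo $t-\lambda$ whose image under the given mapping has no solution, while $\MA$ solves uncountably many of the original congruences at once. This way of combining the two axioms is modelled on B. Veli\v{c}kovi\'c's work on automorphisms of $\mathcal{P}(\omega)/\mathrm{fin}$ \cite{Vel93}. The use of the ranges of the operators $t-\lambda$ in automatic continuity goes back to \cite{JS69}. The answers to $(Q1)$ and $(Q2)$ are deduced in Theorems \ref{t norm}, \ref{t semiprime} and \ref{t derivation}.

\section{Preliminaries}

All spaces and algebras are complex. For a Banach algebra $A$ we write $A^\#$ for the algebra obtained by adjoining an identity, $\spec(a)$ for the spectrum of $a$ in $A^\#$, and $\Rad(A)$ for the Jacobson radical. A \emph{rational circle} (resp., an open \emph{rational disc}) has centre in $\mathbb{Q}+i\mathbb{Q}$ and positive rational radius.\smallskip

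Let $\theta:E\to F$ be a linear mapping between Fr\'echet spaces. Its \emph{separating space} $\Sep(\theta)$ consists of the limits of the convergent sequences $(\theta x_n)$ with $x_n\to0$. It is a closed subspace of $F$. The closed graph theorem shows that, for a continuous linear mapping $R$ from $F$ into a Fr\'echet space, $R\theta$ is continuous if and only if $R$ vanishes on $\Sep(\theta)$ (cf. \cite[\S 1]{Sin}). We shall use three classical theorems.
\begin{enumerate}[$(F1)$]
\item The separating space of an epimorphism between Banach algebras lies in the radical of the range (Johnson \cite{John}; see also \cite{Dales}).
\item A Banach algebra all of whose elements are nilpotent is a nilpotent algebra (Grabiner \cite{Grab}).
\item A semisimple Banach algebra in which every element has finite spectrum is finite dimensional (Kaplansky \cite{Kap}).
\end{enumerate}

Let $\|.\|_1$ and $\|.\|_2$ be complete algebra norms, possibly equal, on one algebra $A$, and denote the resulting Banach algebras by $A_1$ and $A_2$. A linear mapping $S:A_1\to A_2$ is \emph{intertwining} if, for every $a\in A$, the mappings
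$$K_a:x\mapsto S(ax)-aS(x)\qquad\hbox{and}\qquad x\mapsto S(xa)-S(x)a$$
are continuous from $A_1$ to $A_2$. In this case $\Sep(S)$ is a closed two-sided ideal of $A_2$. The identity $A_1\to A_2$ is intertwining, and so is every derivation on a Banach algebra.\smallskip

We write $[Z]^2$ for the set of two-element subsets of $Z$. The two axioms read as follows.\smallskip

$\OCA$: \emph{If $Z$ is a separable metrisable space and $\mathcal K\subseteq[Z]^2$ is open, then either there is an uncountable $H\subseteq Z$ with $[H]^2\subseteq\mathcal K$, or $Z$ is a countable union of sets $Z_j$ with $[Z_j]^2\cap\mathcal K=\emptyset$.}\smallskip

$\MA$: \emph{In a partial order without uncountable antichains, any $\aleph_1$ dense sets are met by a single filter.}\smallskip

Both follow from the Proper Forcing Axiom, and their conjunction is consistent if ZFC is (see \cite{Tod} and \cite{Vel92}). We apply $\MA$ in the following standard form. If $(\pi_\alpha)_{\alpha<\omega_1}$ are elements of such a partial order and $D_1,D_2,\ldots$ are dense, then some filter meets every $D_n$ and contains $\pi_\alpha$ for uncountably many $\alpha$. Indeed, the chain condition gives an element below which each of the sets $\{\pi:\pi\leq\pi_\alpha\hbox{ for some }\alpha\geq\beta\}$, $\beta<\omega_1$, is dense, and we apply the axiom below that element.

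\section{The separating space of an intertwining mapping}

We begin with the stability lemma of Jewell and Sinclair \cite{JeSi}, in the version for Fr\'echet spaces due to M.P. Thomas \cite{Tho}. We include the short proof.

\begin{lemma}\label{l stability}
Let $\theta:E\to F$ be a linear mapping between Fr\'echet spaces. Let $T_n$ and $R_n$ be continuous operators on $E$ and $F$, respectively, such that each $\theta T_n-R_n\theta$ is continuous. If $\nu$ is a continuous seminorm on $F$, then the $\nu$-closures $V_n$ of $R_1\cdots R_n\Sep(\theta)$ are eventually constant.
\end{lemma}

\begin{proof}
Since $R_n\Sep(\theta)\subseteq\Sep(\theta)$, the spaces $V_n$ decrease. Suppose they do not stabilise. After grouping consecutive factors, we may assume that $V_{n+1}\neq V_n$ for all $n$. Choose functionals $\psi_n$ with $|\psi_n|\leq\nu$ which vanish on $V_{n+1}$ but not on $V_n$, and put $P_n=T_1\cdots T_n$. As $\theta P_n-R_1\cdots R_n\theta$ is continuous, $\psi_n\theta P_{n+1}$ is continuous and $\psi_n\theta P_n$ is not.

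Fix a complete invariant metric on $E$. We can choose $x_1,x_2,\ldots$ inductively so that $P_mx_m$ and the vectors $T_{n+2}\cdots T_mx_m$ $(n<m)$ are within $2^{-m}$ of zero, $|\psi_n\theta P_mx_m|\leq2^{-m}$ for $n<m$, and
$$|\psi_m\theta P_mx_m|\geq m+1+\nu\Big(\theta\sum_{j<m}P_jx_j\Big).$$
Let $x=\sum_mP_mx_m$. The continuity of $\psi_n\theta P_{n+1}$ gives $|\psi_n\theta(\sum_{m>n}P_mx_m)|\leq1$. Hence $\nu(\theta x)\geq n$ for every $n$, which is absurd.
\end{proof}

\begin{lemma}\label{l dense range}
Let $\theta:E\to F$ be as above, and let $T$ and $R$ be continuous operators on $E$ and $F$ such that $\theta T-R\theta$ is continuous. For each continuous seminorm $\nu$ on $F$, there are only finitely many $\lambda\in\CC$ for which some $\nu$-continuous functional vanishes on $(R-\lambda)\Sep(\theta)$ but not on $\Sep(\theta)$. Consequently, $(R-\lambda)\Sep(\theta)$ is dense in $\Sep(\theta)$ for all but countably many $\lambda$.
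\end{lemma}

\begin{proof}
Suppose that $\lambda_1,\lambda_2,\ldots$ are distinct numbers with such functionals $\psi_1,\psi_2,\ldots$. For every polynomial $g$ and $y\in\Sep(\theta)$ we have $\psi_n(g(R)y)=g(\lambda_n)\psi_n(y)$. Thus, with $R_n=R-\lambda_n$ and $T_n=T-\lambda_n$, the functional $\psi_{n+1}$ vanishes on $V_{n+1}$ but not on $V_n$. This contradicts Lemma \ref{l stability}. The last statement follows from the Hahn--Banach theorem, because the topology of $F$ is given by an increasing sequence of seminorms.
\end{proof}

The following consequences are familiar. Part $b)$ is a form of G.R. Allan's \emph{finite closed descent} \cite{All}.

\begin{lemma}\label{l descent}
Let $S:A_1\to A_2$ be intertwining, let $I=\Sep(S)$, and let $a\in I$. Then:
\begin{enumerate}[$a)$]
\item $\spec(a)$ is finite;
\item some power $b$ of $a$ satisfies, with closures taken in $A_2$,
\begin{equation}\label{eq descent}
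b\in\overline{b^nI}\cap\overline{Ib^n}\qquad(n\in\NN).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
$a)$ Let $\lambda\neq0$ be a boundary point of $\spec(a)$. Then $a-\lambda$ is a non-invertible limit of invertible elements, so it has no right inverse. Hence there is a continuous functional $\psi$ on $A_2^\#$ with $\psi(1)=1$ which vanishes on $(a-\lambda)A^\#$. It does not vanish on $I$, since $\psi(a)=\lambda$. Lemma \ref{l dense range}, applied to left multiplication by $a$, shows that the boundary of $\spec(a)$ is finite. So $\spec(a)$ is finite.\smallskip

$b)$ By Lemma \ref{l stability} there is $m\geq1$ such that $\overline{a^nI}$ and $\overline{Ia^n}$ do not depend on $n\geq m$. Take $b=a^{m+1}$, which lies in $a^mI\cap Ia^m$.
\end{proof}

We now construct the pencil. The reader may think of $q$ as $pt$ and of $c_j$ as $t^jc_0$, where $t$ is a limit of rational functions of $b$ whose one-point spectra visit the centres of all rational circles. The limit $t$ itself does not exist in the algebra.

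\begin{proposition}\label{p pencil}
Let $I$ be a closed ideal of a Banach algebra $A$ such that every element of $I$ has finite spectrum. Let $b$ be a non-zero quasinilpotent element of $I$ satisfying $(\ref{eq descent})$. Then there exist $p,q,c_0,c_1,\ldots\in A$ and $C>0$ with the following properties:
\begin{enumerate}[$a)$]
\item $qc_j=pc_{j+1}$ for every $j\geq0$;
\item $pc_0b^2\neq0$;
\item for every rational circle $\gamma$ there is $\tau_\gamma\in A^\#$, whose spectrum consists of the centre of $\gamma$ alone, such that
$$\|(\tau_\gamma-\zeta)^{-1}(q-\zeta p)\|\leq C\qquad(\zeta\in\gamma).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Put $J=\overline{bI}$. By $(\ref{eq descent})$, $b$ is not nilpotent, $b\in J$, and $b^mJ$ is a dense subspace of $J$ for every $m$. Call $(u,t,c)$ \emph{admissible} if $u$ is invertible in $A^\#$, $c\in J$, and $t=\rho(b)$ for a rational function $\rho$ with no pole at $0$. Note that $\spec(t)=\{\rho(0)\}$.\smallskip

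We claim that, given an admissible $(u,t,c)$, $\mu\in\CC$, $m\in\NN$ and $\varepsilon>0$, there is an admissible $(u',t',c')$ with $\spec(t')=\{\mu\}$ and
\begin{equation}\label{eq step}
\|u'b-ub\|<\varepsilon,\quad\|u'bt'-ubt\|<\varepsilon,\quad\|(t')^jc'-t^jc\|<\varepsilon\quad(0\leq j\leq m).
\end{equation}
Choose $d\in J$ with $\|t^j(b^md-c)\|<\varepsilon$ for $0\leq j\leq m$. Since $ub\in\overline{Ib^2}$, there is $g\in I$ with $\|gb^2-ub\|<\varepsilon$ and $\|(gb^2-ub)t\|<\varepsilon$. The spectrum of $g$ is finite. By adding a small scalar we may therefore replace $g$ with an invertible element of $A^\#$ satisfying the same inequalities. Let $h=\mu-\rho(0)$ and, for $\zeta\neq0$, define
$$u_\zeta=g(b-\zeta),\qquad t_\zeta=t+h\zeta(\zeta-b)^{-1},\qquad c_\zeta=(b-\zeta)^md.$$
This triple is admissible and $\spec(t_\zeta)=\{\mu\}$. Moreover,
$$t_\zeta(b-\zeta)=t(b-\zeta)-h\zeta\longrightarrow tb\qquad(\zeta\to0).$$
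Since $b$, $t$ and $t_\zeta$ commute, it follows that, as $\zeta\to0$,
$$u_\zeta b\to gb^2,\qquad u_\zeta bt_\zeta\to gb^2t,\qquad t_\zeta^jc_\zeta=\big(t_\zeta(b-\zeta)\big)^j(b-\zeta)^{m-j}d\to t^jb^md$$
for $0\leq j\leq m$. Any sufficiently small $\zeta$ proves the claim.\smallskip

As $b^4\neq0$, there is $\eta>0$ such that $xyb^2\neq0$ whenever $\|x-b\|,\|y-b\|\leq\eta$. List the rational circles as $\gamma_1,\gamma_2,\ldots$, with centres $\mu_1,\mu_2,\ldots$. Starting from $(u_0,t_0,d_0)=(1,0,b)$, we define admissible triples $(u_n,t_n,d_n)$ with $\spec(t_n)=\{\mu_n\}$ for $n\geq1$. Once the $n$-th triple is known, we set
$$p_n=u_nb,\quad q_n=u_nbt_n,\quad\tau_n=u_nt_nu_n^{-1},\quad M_n=\max_{\zeta\in\gamma_n}(1+|\zeta|)\|(\tau_n-\zeta)^{-1}\|.$$
The $n$-th triple is obtained from its predecessor by $(\ref{eq step})$, with $\mu=\mu_n$, $m=n$ and $\varepsilon=2^{-n}\min\{\eta,M_1^{-1},\ldots,M_{n-1}^{-1}\}$.

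The limits $p=\lim_np_n$, $q=\lim_nq_n$ and $c_j=\lim_nt_n^jd_n$ exist in $A$. They satisfy $a)$ because $q_nt_n^jd_n=p_nt_n^{j+1}d_n$, and $b)$ by the choice of $\eta$. Finally, $q_n-\zeta p_n=(\tau_n-\zeta)p_n$, and both $\|p-p_n\|$ and $\|q-q_n\|$ are at most $M_n^{-1}$. For $\zeta\in\gamma_n$ we obtain
$$\|(\tau_n-\zeta)^{-1}(q-\zeta p)\|\leq\|p_n\|+1\leq\|b\|+\eta+1,$$
which is $c)$.
\end{proof}

\section{Automatic continuity}

\subsection{Quasinilpotent elements of separating ideals}

Each of the two alternatives in $\OCA$ will be excluded by one auxiliary result. The first of these holds in ZFC.

\begin{lemma}\label{l sigma}
Let $f$ be a linear functional on a separable Banach space $W$. If $W$ is a countable union of sets on each of which $f$ is uniformly continuous, then $f$ is continuous.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,\ldots$ be the given sets, and let $f_j$ be the continuous extension of $f|_{Y_j}$ to $\overline{Y_j}$. Denote by $\mathcal L$ the set of continuous real linear mappings $L:W\to\CC$ such that, for some $l$, the function $f_l-L$ is defined and constant on a non-empty open subset of $W$. Since $W$ has a countable base, $\mathcal L$ is countable.

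In $W^2\times(0,\infty)^2$, consider the closed sets $B_{ijl}$ of all $(u,v,s,s')$ for which $u\in\overline{Y_i}$, $v\in\overline{Y_j}$, $su+s'v\in\overline{Y_l}$ and
\begin{equation}\label{eq pexider}
f_l(su+s'v)=sf_i(u)+s'f_j(v).
\end{equation}
The set $G$ of points lying on the boundary of no $B_{ijl}$ is comeagre. Take $(u,v,s,s')\in G$, and choose indices with $u\in Y_i$, $v\in Y_j$ and $su+s'v\in Y_l$. Our point belongs to $B_{ijl}$, hence to its interior. For small $h\in W$ put
$$g(h)=f_l(su+s'v+h)-f_l(su+s'v).$$
Replacing $u$ with $u+h/s$ and $v$ with $v+h'/s'$ in $(\ref{eq pexider})$ shows that $g(h+h')=g(h)+g(h')$ for small $h,h'$. Being continuous, $g$ agrees near $0$ with some $L\in\mathcal L$. Varying $s$ and $s'$ in $(\ref{eq pexider})$ now gives $L(u)=f(u)$ and $L(v)=f(v)$.

The vectors at which two different members of $\mathcal L$ agree form a meagre set. By the Kuratowski--Ulam theorem we can fix $u$ outside this set, and $s,s'$, so that $(u,v,s,s')\in G$ for comeagre many $v$. Only one $L\in\mathcal L$ satisfies $L(u)=f(u)$. This $L$ agrees with $f$ on a comeagre subgroup of $W$, hence everywhere.
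\end{proof}

The second result is a Chinese remainder theorem for uncountably many congruences.

\begin{proposition}\label{p interpolation}
Assume $\MA$. Let $T$ be a continuous operator on a separable Fr\'echet space $X$, let $\nu$ be a continuous seminorm on $X$, and let $k$ be a continuous linear mapping from a normed space $W$ into $X$. Suppose that $\lambda_\alpha\in\CC$ and $w_\alpha\in W$ $(\alpha<\omega_1)$ are such that each $T-\lambda_\alpha$ has dense range and
$$\|w_\alpha-w_\beta\|<|\lambda_\alpha-\lambda_\beta|^2\qquad(\alpha\neq\beta).$$
Then there are an uncountable set $H\subseteq\omega_1$ and vectors $x,y_\alpha\in X$ such that
\begin{equation}\label{eq system}
x-k(w_\alpha)=(T-\lambda_\alpha)y_\alpha,\qquad\nu(y_\alpha-y_\beta)\leq|\lambda_\alpha-\lambda_\beta|^{1/2}\qquad(\alpha,\beta\in H).
\end{equation}
\end{proposition}

\begin{proof}
The numbers $\lambda_\alpha$ are distinct. Fix a complete invariant metric on $X$, and use the maximum metric on finite powers of $X$. For a non-empty finite set $F\subseteq\omega_1$, let $E_F$ be the space of tuples $(x,(y_\alpha)_{\alpha\in F})$ which satisfy $(\ref{eq system})$ on $F$, with strict inequalities for $\alpha\neq\beta$. Note that $(k(w_\alpha),0)\in E_{\{\alpha\}}$.

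A \emph{condition} is a triple $(F,U,n)$, where $n\in\NN$ and $U$ is a non-empty open subset of $E_F$ of diameter at most $1/n$. We write $(F',U',n')\leq(F,U,n)$ if $F'\supseteq F$, $n'\geq n$, and all points of $U'$ restrict to points of $U$. Two conditions $(F,U,n)$ and $(F',U',n')$ are compatible as soon as some point of $E_{F\cup F'}$ has its two restrictions in $U$ and $U'$.\smallskip

We first claim that the points with $y_\alpha\in(T-\lambda_\alpha)X$ for all $\alpha\in F$ are dense in $E_F$. Put $P(z)=\prod_{\alpha\in F}(z-\lambda_\alpha)$ and $P_\alpha(z)=P(z)/(z-\lambda_\alpha)$. Given a point of $E_F$, the density of the ranges provides arbitrarily small vectors $r_\alpha\in y_\alpha+(T-\lambda_\alpha)X$. Let
$$u=-\sum_{\alpha\in F}P_\alpha(\lambda_\alpha)^{-2}P_\alpha(T)r_\alpha.$$
The tuple $(x+P(T)u,(y_\alpha+P_\alpha(T)u)_\alpha)$ solves the same equations and is close to the given point. Also $P_\alpha(T)u\equiv-r_\alpha\equiv-y_\alpha$ modulo $(T-\lambda_\alpha)X$, which proves the claim.\smallskip

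Next we show that any uncountable family of conditions has two compatible members. In each member $(F,U,n)$ select a point of $U$ of the form $(x,((T-\lambda_\alpha)v_\alpha)_\alpha)$. Passing to an uncountable subfamily, we may assume that all the sets $F$ have the same size $l$, and that for a fixed $\varepsilon>0$ each $U$ contains the $\varepsilon$-ball of $E_F$ about its selected point. Enumerate each $F$, and attach to the condition the tuple
$$((\lambda_j)_j,x,(v_j)_j)\in\CC^l\times X^{l+1}.$$
By separability, the tuple of some member $(F,U,n)$ is the limit of the tuples of a sequence of other members $(F',U',n')$. We suppress the index of this sequence, mark its data with primes, and take all limits along it.

Write $k_j$ and $k_j'$ for the vectors $k(w_\alpha)$ corresponding to the $j$-th elements of $F$ and $F'$, and put $h_j=\lambda_j'-\lambda_j$. These two elements coincide exactly when $h_j=0$. Let $d_j=(k_j'-k_j)/h_j$, or $d_j=0$ if $h_j=0$. Our hypothesis on the $w_\alpha$ gives $d_j\to0$, and therefore
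$$r_j:=(T-\lambda_j)(d_j-h_jv_j)\longrightarrow0.$$
Put $Q_j(z)=(z-\lambda_j)(z-\lambda_j')$. From $x-k_j=(T-\lambda_j)^2v_j$ we get
$$x+r_j-k_j=Q_j(T)v_j+(T-\lambda_j)d_j.$$
The polynomials $Q_j$ converge to the pairwise coprime polynomials $(z-\lambda_j)^2$. So, eventually, there are polynomials $e_i$ and $g_{ij}$, of degree less than $2l$ and with convergent coefficients, such that $e_i=\delta_{ij}+Q_jg_{ij}$ for all $i,j$. Define
$$\tilde x=x+\sum_ie_i(T)r_i,\qquad\tilde v_j=v_j+\sum_ig_{ij}(T)r_i,$$
$$\tilde y_j=(T-\lambda_j')\tilde v_j+d_j,\qquad\tilde y_j'=(T-\lambda_j)\tilde v_j+d_j.$$
Then $\tilde x-k_j=Q_j(T)\tilde v_j+(T-\lambda_j)d_j$, and hence
$$\tilde x-k_j=(T-\lambda_j)\tilde y_j,\qquad\tilde x-k_j'=(T-\lambda_j')\tilde y_j',\qquad\tilde y_j'-\tilde y_j=h_j\tilde v_j.$$
Here $\tilde x\to x$, $\tilde v_j\to v_j$, and both $\tilde y_j$ and $\tilde y_j'$ tend to $(T-\lambda_j)v_j$.

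These vectors eventually form a point of $E_{F\cup F'}$. Indeed, $\tilde y_j=\tilde y_j'$ if $h_j=0$, while otherwise $\nu(\tilde y_j'-\tilde y_j)=O(|h_j|)$ is eventually less than $|h_j|^{1/2}$. The inequalities involving two different indices $i\neq j$ eventually hold because they are strict in the limit. The restriction of this point to $F$ tends to the selected point of $U$, and the distance from its restriction to $F'$ to the selected point of $U'$ tends to $0$. Thus the two conditions are eventually compatible.\smallskip

For each $\alpha$ pick a condition whose finite set is $\{\alpha\}$. By $\MA$ there is a filter which contains uncountably many of them and meets all the dense sets $\{(F,U,n):n\geq m\}$. Let $H$ be the union of the sets $F$ occurring in this filter. For each finite subset of $H$, the restrictions of the sets $U$ form a Cauchy filter base. The limits define $x$ and $y_\alpha$ $(\alpha\in H)$, and they satisfy the closed conditions $(\ref{eq system})$.
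\end{proof}

All our applications will follow from the next theorem.

\begin{theorem}\label{t main}
Assume $\OCA$ and $\MA$. Let $S:A_1\to A_2$ and $S':A_2\to A_1$ be intertwining mappings. Then every quasinilpotent element of $\Sep(S)\cap\Sep(S')$ is nilpotent.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{l descent} there is a non-zero quasinilpotent $b\in\Sep(S)\cap\Sep(S')$ which satisfies $(\ref{eq descent})$ in $A_2$, with $I=\Sep(S)$. Let $p,q,c_j,C$ and $\tau_\gamma$ be given by Proposition \ref{p pencil}, applied in $A_2$.

Choose a norm-one functional $\phi\in A_2^*$ with $\phi(pc_0b^2)\neq0$, and a null sequence in $A_1$ whose image under $S$ converges to $b$. Let $W$ be the closed linear span of that sequence in $A_1$, and define
$$\Theta(w)=S(pc_0bw),\qquad f(w)=\phi(\Theta(w))\qquad(w\in W).$$
Along the chosen sequence $\Theta$ converges to $pc_0b^2$. Thus $f$ is discontinuous on the separable Banach space $W$.\medskip

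\emph{Step 1: an operator representing the pencil.} Let $T(x_0,x_1,\ldots)=(x_1,x_2,\ldots)$ be the shift on sequences in $A$. The space
$$E=\{(x_j)_{j\geq0}:qx_j=px_{j+1}\hbox{ for all }j\}$$
is $T$-invariant, and it is a Fr\'echet space for coordinatewise convergence in $A_2$. Applying $S'$ to each coordinate gives a linear mapping $\theta$ from $E$ into the Fr\'echet space $\prod_{j\geq0}A_1$, and $\theta$ commutes with $T$.

Every $(y_j)\in\Sep(\theta)$ satisfies $qy_j=py_{j+1}$. Indeed, if $x^{(n)}\to0$ in $E$ and $\theta x^{(n)}\to(y_j)$, then, $S'$ being intertwining,
$$qy_j=\lim_nS'(qx_j^{(n)})=\lim_nS'(px_{j+1}^{(n)})=py_{j+1}.$$
Moreover, $\Sep(\theta)$ contains $k(w):=(c_jbw)_j$ for every $w\in W$. To see this, note that $bw\in\Sep(S')$, and take $a_n\to0$ in $A_2$ with $S'(a_n)\to bw$. Then $(c_ja_n)_j$ is a null sequence in $E$ whose image tends to $k(w)$. Clearly $k:W\to\Sep(\theta)$ is continuous.

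By Lemma \ref{l dense range} there is a countable dense set $\Lambda_0\subseteq\CC$ such that $(T-\lambda)\Sep(\theta)$ is dense in $\Sep(\theta)$ for $\lambda\in\Lambda_0$. Starting with $X_0=\overline{k(W)}$, choose separable closed subspaces $X_n$ of $\Sep(\theta)$ with
$$X_n+TX_n\subseteq X_{n+1},\qquad X_n\subseteq\overline{(T-\lambda)X_{n+1}}\quad(\lambda\in\Lambda_0).$$
The closure $X$ of their union is a separable $T$-invariant Fr\'echet space. Put
$$\Lambda=\{\lambda\in\CC:|\lambda|<1\hbox{ and }(T-\lambda)X\hbox{ is dense in }X\}.$$
For each open $U\subseteq X$, the set of $\lambda$ for which $(T-\lambda)X$ meets $U$ is open. Therefore $\Lambda$ is a dense $G_\delta$ subset of the unit disc.\medskip

\emph{Step 2: the colouring.} Fix a countable dense subset of each rational circle $\gamma$. As $\gamma$ varies and $\zeta$ runs over these subsets, the functionals
$$\psi(y)=\phi((\tau_\gamma-\zeta)^{-1}y)\qquad(y\in A_2)$$
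form a countable set $\Psi\subseteq A_2^*$. For $\psi\in\Psi$ and $\lambda\in\CC$, let $m_\psi(\lambda)$ be the norm of the functional $y\mapsto\psi((q-\lambda p)y)$ on $A_2$. The function $m_\psi$ is Lipschitz with constant $\|\psi\|\|p\|_2$. If $\psi$ is the functional defined by $\gamma$ and $\zeta$, then $m_\psi(\zeta)\leq C$.

Give $Z=\Lambda\times W$ the separable metrisable topology induced by the injection
$$(\lambda,w)\mapsto\big(\lambda,w,f(w),(\psi\Theta(w))_{\psi\in\Psi}\big)\in\CC\times W\times\CC\times\CC^\Psi.$$
A pair $\{(\lambda,w),(\lambda',w')\}$ belongs to $\mathcal K$ if
\begin{equation}\label{eq colour 1}
\|w-w'\|_1<|\lambda-\lambda'|^2
\end{equation}
and, for some $\psi\in\Psi$,
\begin{equation}\label{eq colour 2}
|f(w-w')|\,|\psi\Theta(w-w')|>m_\psi(\lambda)+m_\psi(\lambda')+\|\psi\|\,|\lambda-\lambda'|^{1/2}.
\end{equation}
The set $\mathcal K$ is open. We shall contradict both alternatives of $\OCA$.\medskip

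\emph{Step 3: no uncountable set has all its pairs in $\mathcal K$.} Suppose that $\{(\lambda_\alpha,w_\alpha):\alpha<\omega_1\}$ is such a set. By $(\ref{eq colour 1})$, Proposition \ref{p interpolation} applies with $\nu((x_j)_j)=\|x_0\|_1$. It yields $H$, $x=(x_j)_j$ and $y_\alpha\in X$. Let $a_\alpha\in A$ be the zeroth coordinate of $y_\alpha$. Take the zeroth coordinate in $(\ref{eq system})$, multiply it on the left by $p$, and use the relation satisfied by the elements of $X$. We obtain
$$px_0-pc_0bw_\alpha=(q-\lambda_\alpha p)a_\alpha,\qquad\|a_\alpha-a_\beta\|_1\leq|\lambda_\alpha-\lambda_\beta|^{1/2}\qquad(\alpha,\beta\in H).$$
Applying $S$ gives
\begin{equation}\label{eq image}
S(px_0)-\Theta(w_\alpha)=(q-\lambda_\alpha p)S(a_\alpha)+(K_q-\lambda_\alpha K_p)(a_\alpha),
\end{equation}
where $K_p,K_q:A_1\to A_2$ are bounded. After shrinking $H$ to an uncountable subset, we may assume that $\|a_\alpha\|_1$ and $\|S(a_\alpha)\|_2$ are bounded on $H$. The last terms of $(\ref{eq image})$, for $\alpha$ and $\beta$, then differ in norm by at most a constant multiple of $|\lambda_\alpha-\lambda_\beta|^{1/2}$. Subtracting the two equations, we find $M>0$ such that
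$$|\psi\Theta(w_\alpha-w_\beta)|\leq M\big(m_\psi(\lambda_\alpha)+m_\psi(\lambda_\beta)+\|\psi\|\,|\lambda_\alpha-\lambda_\beta|^{1/2}\big)$$
for all $\psi\in\Psi$ and $\alpha,\beta\in H$. Comparison with $(\ref{eq colour 2})$ gives $|f(w_\alpha)-f(w_\beta)|>1/M$ whenever $\alpha\neq\beta$. This is impossible for uncountably many complex numbers.\medskip

\emph{Step 4: if $Z=\bigcup_jZ_j$, then some $Z_j$ contains a pair from $\mathcal K$.} For each $j$ and each rational disc $\Delta$, let $Y_{j,\Delta}$ be the set of all $w\in W$ such that $\{\lambda\in\Delta:(\lambda,w)\in Z_j\}$ is dense in $\Delta$. Since $\Lambda$ is not meagre, these countably many sets cover $W$. By Lemma \ref{l sigma}, $f$ fails to be uniformly continuous on one of them, say $Y_{j,\Delta}$. Hence there is $\varepsilon>0$ such that $Y_{j,\Delta}$ contains arbitrarily close vectors $w,w'$ with $|f(w-w')|\geq\varepsilon$.

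Choose a rational circle $\gamma\subseteq\Delta$ of radius $\varrho<\varepsilon^2/(2C+3)$, and put
$$M=\max_{\zeta\in\gamma}\|(\tau_\gamma-\zeta)^{-1}\|_2.$$
Take $\delta>0$ so small that the $3\delta$-neighbourhood of $\gamma$ lies in $\Delta$, $3\delta M\|p\|_2\leq1$ and $M\sqrt{3\delta}\leq1$. Now choose $w,w'\in Y_{j,\Delta}$ with $\|w-w'\|_1<\delta^2$ and $|f(w-w')|\geq\varepsilon$. As $\gamma$ surrounds the spectrum of $\tau_\gamma$,
$$f(w-w')=\frac1{2\pi i}\int_\gamma\phi\big((\zeta-\tau_\gamma)^{-1}\Theta(w-w')\big)\,d\zeta.$$
The modulus of the integrand is therefore at least $\varepsilon/\varrho$ at some point of $\gamma$. So there is $\zeta$ in our dense subset of $\gamma$ whose functional $\psi\in\Psi$ satisfies
$$|f(w-w')|\,|\psi\Theta(w-w')|>2C+3.$$
We also have $\|\psi\|\leq M$ and $m_\psi(\zeta)\leq C$.

By the definition of $Y_{j,\Delta}$, there are $\lambda$ and $\lambda'$ with $(\lambda,w),(\lambda',w')\in Z_j$ and
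$$|\lambda-\zeta|<\delta/2,\qquad|\lambda'-(\zeta+2\delta)|<\delta/2.$$
Then $\delta<|\lambda-\lambda'|<3\delta$, so $(\ref{eq colour 1})$ holds. Furthermore, $m_\psi(\lambda)$ and $m_\psi(\lambda')$ are at most $C+1$, and $\|\psi\|\,|\lambda-\lambda'|^{1/2}\leq1$. Hence $(\ref{eq colour 2})$ holds as well, and this pair lies in $\mathcal K$.\medskip

Steps 3 and 4 together contradict $\OCA$.
\end{proof}

\subsection{Uniqueness of the complete norm}

We can now answer $(Q1)$. An isomorphism between Banach algebras is the same thing as a pair of complete norms on one algebra, so we state the result in the latter form.

\begin{theorem}\label{t norm}
Assume $\OCA$ and $\MA$. Given two complete algebra norms on an algebra $A$, the separating ideal $I$ of the identity $A_1\to A_2$ is nilpotent. It is closed for both norms, and the two quotient norms on $A/I$ are equivalent. In particular, every semiprime Banach algebra has a unique complete algebra norm, up to equivalence.
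\end{theorem}

\begin{proof}
Let $S:A_1\to A_2$ and $S':A_2\to A_1$ be the identity mappings. If $a_n\to0$ in $A_1$ and $a_n\to a$ in $A_2$, then $a-a_n$ tends to $0$ in $A_2$ and to $a$ in $A_1$. By symmetry $I=\Sep(S)=\Sep(S')$, and this ideal is closed for both norms. Its elements are quasinilpotent by $(F1)$, hence nilpotent by Theorem \ref{t main}. So $I$ is nilpotent by $(F2)$. Finally, the quotient mappings $A_1\to A_2/I$ and $A_2\to A_1/I$ are continuous, which gives the equivalence of the quotient norms.
\end{proof}

\subsection{Derivations}

The separating ideal of a general intertwining mapping need not lie in the radical a priori. However, it exceeds its own radical by only finitely many dimensions.

\begin{lemma}\label{l finite}
Assume $\OCA$ and $\MA$. Let $S$ be an intertwining mapping from a Banach algebra $A$ into itself, and put $I=\Sep(S)$ and $N=I\cap\Rad(A)$. Then $N$ is nilpotent, and $I/N$ is finite dimensional and semisimple.
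\end{lemma}

\begin{proof}
Theorem \ref{t main}, with $S'=S$, shows that every element of the closed ideal $N$ is nilpotent, and $(F2)$ gives the first assertion. Since $N=\Rad(I)$, the Banach algebra $I/N$ is semisimple. Its elements have finite spectrum by Lemma \ref{l descent}, so $(F3)$ applies.
\end{proof}

\begin{theorem}\label{t semiprime}
Assume $\OCA$ and $\MA$. Every intertwining mapping from a semiprime Banach algebra into itself is continuous. In particular, every derivation on a semiprime Banach algebra is continuous.
\end{theorem}

\begin{proof}
In the notation of Lemma \ref{l finite}, $N=\{0\}$. Thus $I$ is finite dimensional and has an identity $e$ (we take $e=0$ if $I=\{0\}$). The mapping $x\mapsto S(ex)$ is continuous, because $eA\subseteq I$ is finite dimensional. Hence $x\mapsto eS(x)=S(ex)-K_e(x)$ is continuous, and so $I=eI=\{0\}$.
\end{proof}

For derivations there is a corresponding statement in every Banach algebra. The reduction to the radical part of the separating ideal is due to Cusack \cite{Cus}; here it follows quickly from Lemma \ref{l finite}.

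\begin{theorem}\label{t derivation}
Assume $\OCA$ and $\MA$. The separating ideal of every derivation $D$ on a Banach algebra $A$ is nilpotent.
\end{theorem}

\begin{proof}
Let $I$ and $N$ be as in Lemma \ref{l finite}, with $S=D$, and suppose that $I\neq N$. Since $N$ is nilpotent, a minimal idempotent of $I/N$ lifts to an idempotent $e\in I$. Then $eAe=eIe=\CC e\oplus M$, where $M=eNe$ is a closed nilpotent ideal of $eAe$. The formula $d(x)=eD(x)e$ defines a derivation on $eAe$, and $d(e)=0$.

If $x\in M$ and $x^n=0$, the Leibniz rule gives $0=d^n(x^n)\in n!\,d(x)^n+M$. As $eAe/M\cong\CC$, it follows that $d(x)\in M$. Therefore $d(eAe)\subseteq M$. On the other hand, there is a null sequence $(a_n)$ in $A$ with $D(a_n)\to e$, and then $d(ea_ne)\to e$. This forces $e\in M$, a contradiction. Hence $I=N$.
\end{proof}

The relative consistency of $\OCA$ and $\MA$ gives our final statement.

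\begin{corollary}
If ZFC is consistent, then so is ZFC together with the assertion that every semiprime Banach algebra has a unique complete algebra norm, up to equivalence, and admits only continuous derivations.$\hfill\Box$
\end{corollary}

\end{document}
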